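\documentclass{article}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\renewcommand{\Pr}{\mathbf{P}}
\newcommand{\ex}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Po}{\mathrm{Poisson}}
\newcommand{\whp}{w.h.p.}
\newcommand{\done}{\hfill$\Box$}

\title{The Tricritical Point for Random $(2+p)$-SAT is Not $2/5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F(n;c,\Delta)$ be a random formula on $n$ variables with about $cn$ clauses of length 2 and $\Delta n$ clauses of length 3. It is known that if $\Delta\le 2/3$, then for every $c<1$ the formula is satisfiable with probability tending to 1. The value $2/3$, which corresponds to $p=2/5$ in the $(2+p)$-SAT model, was conjectured to be best possible. We disprove this conjecture by showing that the best possible value lies between $0.667$ and $31/45=0.688\ldots$ The previous upper bound was $1.001$.

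The same approach shows that the random 3-SAT threshold is at least $32/9=3.555\ldots$, improving the bound $3.52$ from 2003. The proofs analyze no algorithm and use no computer calculation.
\end{abstract}

\section{Introduction}

A random $j$-clause on $n$ variables is a disjunction of $j$ literals, drawn independently and uniformly from the $2n$ possibilities. Let $F(n;c,\Delta)$ be the conjunction of $\Po(cn)$ random 2-clauses and, independently, $\Po(\Delta n)$ random 3-clauses.\footnote{By monotonicity, the theorems also hold with fixed numbers of clauses, and with clauses on distinct variables.} For $c=0$ this is random 3-SAT. For $c=(1-p)r$ and $\Delta=pr$ it is the $(2+p)$-SAT model of density $r$, which Monasson, Zecchina, Kirkpatrick, Selman and Troyansky~\cite{nature} introduced to study the passage from 2-SAT to 3-SAT.

We write \whp\ for ``with probability tending to 1 as $n\to\infty$'', with $c$ and $\Delta$ fixed. Let
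\begin{eqnarray*}
r_3 &=& \sup\{\Delta : F(n;0,\Delta)\mbox{ is satisfiable \whp}\},\\
\Delta_c &=& \sup\{\Delta : F(n;c,\Delta)\mbox{ is satisfiable \whp\ for every }c<1\}.
\end{eqnarray*}
When $c>1$ the 2-clauses alone are \whp\ unsatisfiable~\cite{CR}. So $\Delta_c$ measures how many 3-clauses a barely subcritical 2-SAT formula can absorb. The number $p_c=\Delta_c/(1+\Delta_c)$ is called the \emph{tricritical point}. It is the value of $p$ at which the 3-clauses begin to lower the threshold of $(2+p)$-SAT below $1/(1-p)$.

Achlioptas, Kirousis, Kranakis and Krizanc~\cite{AKKK} proved that $\Delta_c\ge2/3$, that is, $p_c\ge 2/5$. Achlioptas conjectured that equality holds (see~\cite{A,ABM}). Our main result is that it does not.

\begin{theorem}\label{main}
$\Delta_c>2/3$.
\end{theorem}

The next theorem makes this quantitative. It also reduces the interval known to contain $\Delta_c$ by a factor of fifteen.

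\begin{theorem}\label{bounds}
$0.667\le\Delta_c\le 31/45$. In particular, $0.4001<p_c<0.408$.
\end{theorem}

The simplest form of the argument gives a bound throughout the $(c,\Delta)$ plane, and it is new even for $c=0$.

\begin{theorem}\label{three}
If $0\le c<1$ and $(3\Delta/2-c)_+^2<8\Delta(1-c)$, then $F(n;c,\Delta)$ is satisfiable \whp\ In particular,
\[
r_3\ge 32/9 .
\]
\end{theorem}

The table compares these bounds with the best earlier ones known to us. We do not determine either constant exactly.
\[
\begin{array}{l|cc}
 & \Delta_c & r_3\\ \hline
\mbox{Earlier upper bound} & 1.001 & 4.268\\
\mbox{Our upper bound} & 0.688\ldots & \\
\mbox{Our lower bound} & 0.667 & 3.555\ldots\\
\mbox{Earlier lower bound} & 2/3 & 3.52
\end{array}
\]

\subsection{Background}

Achlioptas and Peres~\cite{AP} used a weighted second moment to place the $k$-SAT threshold within $O(k)$ of $2^k\log 2$. Ding, Sly and Sun~\cite{DSS} later found its exact value for large $k$. In 2026 Carenini~\cite{Car} proved that the threshold exists for every $k\ge3$. Another proof appears in~\cite{O1}, and Panchenko~\cite{P26} relates the threshold to the zero-temperature M\'ezard--Parisi formula. The prediction of statistical physics, $r_3\approx4.267$~\cite{MMZ}, has been essentially matched from above~\cite{V,AV}.

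Explicit lower bounds for $k=3$ have lagged behind. The method of~\cite{AP} improved on all algorithms for $k\ge4$ but gave only $2.68$ for $k=3$. The record, $3.52$, comes from analyses of greedy algorithms by Kaporis, Kirousis and Lalas~\cite{KKL} and by Hajiaghayi and Sorkin~\cite{HS}.

Mixed formulas arise in such analyses, because setting variables in a 3-SAT formula shortens some of its clauses. The algorithm {\sc Unit Clause}~\cite{CF} passes through formulas $F(n;c,\Delta)$, and following its trajectory gives both $r_3\ge8/3$ and $\Delta_c\ge2/3$. Upper bounds on $\Delta_c$, in turn, yield exponential lower bounds for backtracking algorithms on satisfiable formulas~\cite{ABM}. The bound $\Delta_c\le2.28$ of~\cite{AKKK} was lowered to $1.001$ by Achlioptas and Menchaca-Mendez~\cite{AM}. On the non-rigorous side, Monasson and Zecchina~\cite{MZ} placed $p_c$ between $2/5$ and $0.416$ by a replica calculation, and a variational calculation of Biroli, Monasson and Weigt~\cite{BMW} supported the value $2/5$.

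Our tools come from spin glass theory. We compare systems with $n$ and $n+1$ variables, as in Aizenman, Sims and Starr~\cite{ASS}. This scheme, with a perturbation by $o(n)$ unit constraints, was applied to random linear equations in~\cite{ACGM}. The perturbations that make a system stable, and that make its observables concentrate, go back to~\cite{AC,GG}. The exchangeable limit is in the style of~\cite{P13}. Our upper bound is a zero-temperature case of the interpolation method~\cite{FL,PT,BGT,AM}, with real-valued fields as in~\cite{MZ}. The passage from few violated clauses to none is in the spirit of the deletion estimates of~\cite{Car,O2}. We prove all the versions we need. The new ingredients are the inequalities extracted from these tools, Lemmas~\ref{linear} and~\ref{pair}--\ref{back}.

Section~\ref{outline} explains the ideas. Section~\ref{ground} states six lemmas and derives the lower bounds from them. The lemmas are proved in Sections~\ref{s:exact}--\ref{s:back}, and the upper bound in Section~\ref{s:upper}. Section~\ref{conc} lists open problems.

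\section{Outline and heuristics}\label{outline}

This section is informal and is not used in the proofs.

\subsection{Unit clauses without an algorithm}

Let $U$ be the least number of clauses violated by an assignment. Call a literal \emph{frozen} if every optimal assignment falsifies it, and let $\beta$ be the fraction of frozen literals. A new random $j$-clause increases $U$ with probability $\beta^j$.

Take a formula on $n+1$ variables, add a unit clause, and satisfy that clause. Compared with $F(n;c,\Delta)$, what remains has on average $c$ more unit clauses, $3\Delta/2-c$ more 2-clauses, and $2\Delta$ fewer 3-clauses. If the effects of these changes add up, then $\ex U$ grows by at most $-\ex[\beta Q(\beta)]$ per variable, where
\begin{equation}\label{Q}
Q(x)=(1-c)-(3\Delta/2-c)\,x+2\Delta x^2 .
\end{equation}
They do add up if the formula already contains a Poisson number of clauses of each length, with large mean, since a few more then leave its distribution almost unchanged.

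So if $Q\ge0$ on $[0,\infty)$, then $\ex U=o(n)$, whatever the distribution of $\beta$ may be. This is the condition in Theorem~\ref{three}. The condition for {\sc Unit Clause} has 6 in place of 8. Both conditions reach the line $c=1$ at $\Delta=2/3$.

\subsection{Near ties}

To pass $2/3$, give the clauses real weights and consider the \emph{cost} $h$ of a literal, the increase in the optimum caused by making it true. For a new variable $x$, let $X$ and $Y$ be the costs of the constraints left behind by setting $x$ true and false. The cost of the literal $x$ is then $(X-Y)_+$. A 2-clause containing $x$ leaves behind a literal, of cost $h_1$. A 3-clause leaves behind a choice between two literals, of cost $\min(h_1,h_2)$.

Suppose that $c=1$, that few literals have positive cost, and that costs of different literals add. Test the equation $h=(X-Y)_+$, in distribution, against a function $\psi$ with $\psi(0)=0$. The first-order terms cancel. If $a\le b$ are the costs of two random literals, the second-order terms give
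\begin{equation}\label{heur}
(3\Delta-2)\,\ex\psi(a)\approx \ex\big[2\psi(b)-\psi(b-a)-\psi(b+a)\big].
\end{equation}
For linear $\psi$ the right side vanishes, and we recover $2/3$. For $\psi(t)=\sqrt t$ it is positive, and it is comparable to $\psi(a)$ when $a$ and $b$ are nearly tied. No distribution can make near ties negligible (Lemma~\ref{ties}). So~\eqref{heur} has no nontrivial solution until $\Delta$ exceeds $2/3$ by a definite amount.

\subsection{Stationarity in place of additivity}

We cannot assume that costs add, since one rearrangement of the optimal assignment may flip many variables at once. What we have is stationarity: the cost of one random literal has the same law after we put a weight $s$ on another, for every $s\in[0,1]$. This family of identities is enough to recover the gain from near ties (Lemma~\ref{pair}). It remains to control the terms of higher order. For this we arrange that the fraction of literals with positive cost is deterministic, and show that it is $O(3\Delta-2)$.

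\section{Groundwork}\label{ground}

A clause of weight $s$ contributes $s$ to the cost of each assignment that violates it. Weights equal 1 unless stated otherwise. For a cost function $H$, the \emph{cost of a literal} is the minimum of $H$ over assignments making it true, less $\min H$. Adding a clause of weight $s$ increases $\min H$ by the minimum of $s$ and the costs of its literals. We write $U(\Phi)$ for the least number of clauses of $\Phi$ violated by an assignment.

We use four standard facts about a family of $\Po(M)$ independent random clauses~\cite{LP}. Let $f$ be a function of the family, and let $Df$ be its change when one more random clause is added.
\begin{itemize}
\item[(P1)] $\frac{d}{dM}\ex f=\ex Df$.
\item[(P2)] Adding one clause, or changing $M$ by $O(1)$, changes the law by $O(M^{-1/2})$ in total variation.
\item[(P3)] (Mecke.) The expectation of a sum over the clauses of the family is $M$ times the expectation of the summand for an added clause. For ordered pairs of clauses the factor is $M^2$.
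\item[(P4)] (Poincar\'e.) $\mathrm{Var} f\le M\,\ex (Df)^2$.
\end{itemize}

The first lemma reduces satisfiability to a bound on $\ex U$. The second supplies such a bound.

\begin{lemma}\label{exact}
Let $0<c<1$. If $\ex U(F(n;c,\Delta))=o(n)$, then $F(n;c',\Delta)$ is satisfiable \whp\ for every $c'\in[0,c)$.
\end{lemma}

\begin{lemma}\label{linear}
Let $c,\Delta>0$. If the polynomial $Q$ in~\eqref{Q} is nonnegative on $[0,1]$, then $\ex U(F(n;c,\Delta))=o(n)$.
\end{lemma}

The hypothesis of Theorem~\ref{three} survives a small increase in $c$, and it implies that $Q\ge0$ on $[0,\infty)$. So the two lemmas prove the theorem. For $c=0$ the hypothesis reads $0<\Delta<32/9$.

\subsection{Landscapes}

We now set $c=1$ and put
\[
\lambda=3\Delta/2,\qquad \mu=1+\lambda .
\]
A \emph{landscape} is a random sequence of functions $E_m:\{0,1\}^m\to[0,\infty)$, $m\ge0$, such that $E_0=0$,
\[
E_m(x)=\min\{E_{m+1}(x,0),E_{m+1}(x,1)\},
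\]
and the law of the sequence is invariant under finite permutations of the coordinates. One should think of $E_m(x)$ as the cost of giving $m$ random literals the truth values $x$.

For functions $f,g$ of the first $m$ coordinates, let
\[
J(g)=\min_x\big(E_m(x)+g(x)\big),\qquad J^g(f)=J(f+g)-J(g).
\]
The functional $J$ determines the landscape, and $J^g$ defines a landscape on the coordinates that $g$ does not use.

In a landscape, a \emph{unit clause} is a function $\one\{x_i=0\}$, and a \emph{binary clause} is a function $\one\{x_i=x_j=0\}$. Let $h_i=J(\one\{x_i=0\})\in[0,1]$. The value of $J$ at a binary clause is then $\min(h_i,h_j)$. Call $g$ \emph{admissible} if it is a finite sum of unit and binary clauses on disjoint coordinates, each multiplied by a weight in $[0,1]$.

A \emph{fresh clause} uses coordinates not used before. Independently of everything else, it is a unit clause with probability $1/\mu$ and a binary clause otherwise. For $t\ge0$, let each of $g_+^t$ and $g_-^t$ be a sum of $\Po(t\mu)$ fresh clauses, independently, and let
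\[
X_t=J(g_+^t),\qquad Y_t=J(g_-^t).
\]

\begin{lemma}\label{limit}
For every $\Delta>0$ there is a landscape with the following properties, where $q=\Pr[h_1>0]$.
\begin{itemize}
\item[(L1)] For every admissible $g$, the landscape $J^g$ has the same law as $J$.
\item[(L2)] $h_1$ has the same law as $\min\{1,(X_1-Y_1)_+\}$.
\item[(L3)] $\Pr[h_1>0,\,h_2>0]=q^2$.
\item[(L4)] $\limsup_n \ex U(F(n;1,\Delta))/n\le(1+\Delta)\,q$.
\end{itemize}
\end{lemma}

Fix such a landscape. We will show that $q=0$ when $\Delta=0.667$.

By de Finetti's theorem, the $h_i$ are i.i.d.\ given a random tail function $\beta(s)$. Property (L3) says that $\beta(0)=q$ almost surely. Let $g$ be admissible, and let $\mathcal G$ be generated by the landscape on a finite set of coordinates containing those of $g$. For $i$ outside this set, the events $J^g(\one\{x_i=0\})>0$ are exchangeable given $\mathcal G$. By (L1) their limiting frequency is almost surely $q$. Hence, given $\mathcal G$, they are independent with probability $q$. A fresh clause therefore has positive $J^g$-value with conditional probability $\alpha/\mu$, where
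\[
\alpha=q+\lambda q^2 .
\]
Adding fresh clauses one at a time, we conclude that
\begin{equation}\label{free}
\Pr\big[J^g(g_\pm^t)=0\mid\mathcal G\big]=e^{-t\alpha}.
\end{equation}

By (L2), symmetry and~\eqref{free},
\[
2q=\Pr[X_1\ne Y_1]\le\Pr[J(g_+^1+g_-^1)>0]=1-e^{-2\alpha}.
\]
Thus $2q+2q^2+8q^3/3\le-\log(1-2q)\le 2q+3\Delta q^2$. If $q>0$, this gives
\begin{equation}\label{qsmall}
q\le\tfrac38\,(3\Delta-2).
\end{equation}

\subsection{The square root test}

Let $g_1,g_2$ be fresh clauses, and define
\[
u_i=J(g_i),\quad a=\min(u_1,u_2),\quad b=\max(u_1,u_2),\quad w=J(g_1+g_2),\quad \Theta=\ex\sqrt a .
\]
Note that $w\ge b$. We measure how nearly $a$ and $b$ are tied by
\[
T(a,b)=\big(\sqrt{2b}-\sqrt a-\sqrt{b-a}\,\big)\,\one\{b<2a\},
\]
which is nonnegative by concavity of the square root. Finally, let
\[
G(t)=\ex\sqrt{|X_t-Y_t|}.
\]
This is a smooth function, being a Poisson mixture whose $k$th term is at most $\sqrt k$.

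We need three more lemmas. The first replaces additivity of costs. The second, a Hardy-type inequality, shows that near ties carry a fixed share of $\Theta$. The third bounds the terms of higher order.

\begin{lemma}\label{pair}
$\ex\big[\sqrt w+\sqrt{b-a}-2\sqrt b\,\big]\le-\ex T(a,b)$, and $\ex\sqrt{w-b}\le2\Theta$.
\end{lemma}

\begin{lemma}\label{ties}
If $a\le b$ are the order statistics of two i.i.d.\ random variables in $[0,1]$, then $\ex T(a,b)\ge\kappa\,\ex\sqrt a$, where $\kappa=0.0075$.
\end{lemma}

\begin{lemma}\label{back}
$G''(t)\le G''(0)+92\,\mu^2\alpha\, t\,\Theta$ for all $t\ge0$.
\end{lemma}

Let $\Theta_0=\ex\sqrt{\min(h_1,h_2)}$. Given $\beta$, the variables $u_1,u_2$ are i.i.d.\ with tail $(\beta+\lambda\beta^2)/\mu$. So Lemma~\ref{ties} applies conditionally, and
\begin{equation}\label{theta}
\mu^2\Theta=\ex\int_0^1(\beta+\lambda\beta^2)^2\,d\sqrt s\ \ge\ \ex\int_0^1\beta^2\,d\sqrt s=\Theta_0 .
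\end{equation}
Clauses are added to each of $g_+^t$ and $g_-^t$ at rate $\mu$. By (P1), $G(0)=0$ and
\[
G'(0)=2\mu\,\ex\sqrt{u_1}=2\,\ex\sqrt{h_1}+3\Delta\Theta_0 .
\]
In the second derivative, the two new clauses go to the same side or to opposite sides. By Lemmas~\ref{pair} and~\ref{ties},
\[
G''(0)=2\mu^2\,\ex\Big[\big(\sqrt w-\sqrt a-\sqrt b\,\big)+\big(\sqrt{b-a}-\sqrt a-\sqrt b\,\big)\Big]\le-2\mu^2(2+\kappa)\,\Theta .
\]
On the other hand, (L2) and symmetry give $G(1)\ge2\,\ex\sqrt{h_1}$. Substituting these estimates and Lemma~\ref{back} into $G(1)=G'(0)+\int_0^1(1-t)G''(t)\,dt$, we obtain
\begin{equation}\label{key}
\Big(2+\kappa-\frac{46}{3}\,\alpha\Big)\,\mu^2\Theta\le3\Delta\,\Theta_0 .
\end{equation}

Now take $\Delta=0.667$ and suppose that $q>0$, so that $\Theta_0>0$. By~\eqref{qsmall} we have $q\le0.000375$. Hence $\alpha<0.000376$ and $46\alpha/3<0.0058$. Then~\eqref{theta} and~\eqref{key} give $2.0017\le3\Delta=2.001$, a contradiction.

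So $q=0$. By (L4) and monotonicity, $\ex U(F(n;c,0.667))=o(n)$ for every $c\le1$. Lemma~\ref{exact} now gives $\Delta_c\ge0.667$. This proves Theorem~\ref{main} and the lower bound in Theorem~\ref{bounds}.

\section{Proof of Lemma~\ref{exact}}\label{s:exact}

Let the 3-clauses be present from time 0, and let random 2-clauses arrive at rate 1. Let $\Phi_t$ be the formula at time $t$, so that $\Phi_{cn}=F(n;c,\Delta)$. Write $U_t=U(\Phi_t)$, and let $\beta_t$ be the fraction of literals that are false under every optimal assignment of $\Phi_t$. For $j\ge0$ define
\[
\tau_j=\tau_j(\Phi)=\min\big\{cn,\ \inf\{t:U_t>j\}\big\},\qquad
B_j=\ex\int_0^{cn}\beta_t\,\one\{U_t=j\}\,dt .
\]
Constants in this section depend only on $c$ and $\Delta$.

\paragraph{A unit clause costs bounded time.}
We first show that $B_j=O(1)$. If $\ell$ is a random literal, added as a unit clause at time 0, then
\[
B_j=\ex[\tau_j(\Phi)-\tau_j(\Phi+\ell)].
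\]
Let $L$ be the set of literals reachable from $\ell$ through the implications given by the 2-clauses of $\Phi_{cn}$, and let $W$ be the set of their variables. Breadth-first search shows that $L$ is dominated by the set of labels of a $\Po(c)$ Galton--Watson tree with independent uniform labels. As $c<1$, the size of this tree has a finite second moment. Therefore, outside an event of probability $O(1/n)$, the set $L$ contains no complementary pair and no 3-clause has two of its literals on $W$. The exceptional event contributes $O(1)$ to $B_j$.

Let $\Psi_t$ consist of the clauses of $\Phi_t$ that avoid $W$. Consider the 3-clauses with exactly one literal on $W$, this literal being the negation of a member of $L$. Let $\Gamma$ be the set of 2-clauses obtained from them by deleting that literal. Making $L$ true satisfies $\ell$ and every 2-clause of $\Phi_{cn}$ that meets $W$. So, outside the exceptional event,
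\[
U(\Psi_t)\le U(\Phi_t)\quad\mbox{and}\quad U(\Phi_t+\ell)\le U(\Psi_t+\Gamma)\qquad\mbox{for } t\le cn .
\]
Condition on $L$, with no complementary pair. This involves only 2-clauses that meet $W$. Thus $\Gamma$ is independent of $\Psi$, and is distributed exactly as the 2-clauses that $\Psi$ receives in a time interval of length $3\Delta|L|/2$. Adding $\Gamma$ therefore amounts to a shift of time, and
\[
B_j\le\tfrac32\Delta\,\ex|L|+O(1)=O(1).
\]

\paragraph{Few violated clauses buy little time.}
Let $j\ge1$ and $s>0$. If $\tau_{j-1}\le t<\tau_j-s$, then $U_t=U_{t+s}=j$. An optimal assignment of $\Phi_{t+s}$ then violates exactly $j$ clauses, all of them in $\Phi_t$. Each such clause $C$ satisfies
\[
U(\Phi_t)=j,\qquad U(\Phi_t-C)=U(\Phi_{t+s}-C)=j-1 .
\]
Counting these clauses with (P3) gives
\[
j\,\ex(\tau_j-\tau_{j-1}-s)_+\le\int_0^{cn}\ex\Big[\big(t\beta_t^2+\Delta n\beta_t^3\big)\,\one\{U_t=U_{t+s}=j-1\}\Big]dt .
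\]
For $U_{t+s}=U_t$ to hold, no 2-clause arriving in $(t,t+s]$ can have both literals frozen in $\Phi_t$. Given $\Phi_t$, this has probability $e^{-s\beta_t^2}$. Since $xe^{-sx^2}\le s^{-1/2}$, the right side is at most $(1+\Delta)\,n\,s^{-1/2}B_{j-1}$.

Taking $s=(n/j)^{2/3}$ yields $\ex(\tau_j-\tau_{j-1})=O((n/j)^{2/3})$. Summing over $j$,
\[
\ex(\tau_K-\tau_0)=O(n^{2/3}K^{1/3}).
\]
By hypothesis there is $K=o(n)$ such that \whp\ $U_{cn}\le K$, and so $\tau_K=cn$. Hence, for every $c'<c$, \whp\ $\tau_0>c'n$, which means that $\Phi_{c'n}$ is satisfiable. \done

\section{Proof of Lemma~\ref{linear}}

Let $\Phi_n$ be $F(n;c,\Delta)$ together with $\Po(\sqrt n)$ random unit clauses, and let $\beta_n$ be its fraction of frozen literals. A new random $j$-clause increases $U(\Phi_n)$ by 1 with conditional probability $\beta_n^j$, and otherwise leaves it unchanged. By (P1) and (P2), changing the mean number of $j$-clauses by a bounded amount $d_j$, for $j=1,2,3$, changes $\ex U(\Phi_n)$ by
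\[
\sum_j d_j\,\ex\beta_n^j+O(n^{-1/4}).
\]

Let $W_n=\ex U(\Phi_n)+\ex\beta_n$. This is the expected optimum of $\Phi_n$ with one more random unit clause. To bound $W_{n+1}$, make the literal of that clause true. Delete the clauses that contain this literal, and delete its negation from the others. The expected number of clauses that become empty is $O(n^{-1/2})$. The remaining clauses form independent Poisson families of random 1-, 2- and 3-clauses on $n$ variables. Up to $O(n^{-1/2})$, their means are
\[
\sqrt n+c,\qquad cn-c+3\Delta/2,\qquad \Delta n-2\Delta .
\]
For instance, the last mean is $\Delta(n+1)\big(n/(n+1)\big)^3$. Therefore
\begin{eqnarray*}
W_{n+1}&\le&\ex U(\Phi_n)+\ex\big[c\beta_n+(3\Delta/2-c)\beta_n^2-2\Delta\beta_n^3\big]+O(n^{-1/4})\\
&=&W_n-\ex[\beta_nQ(\beta_n)]+O(n^{-1/4}).
\end{eqnarray*}
Since $Q\ge0$ on $[0,1]$, summing over $n$ gives $\ex U(F(n;c,\Delta))\le W_n=O(n^{3/4})$. \done

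\section{Proof of Lemma~\ref{limit}}

\paragraph{A perturbed formula.}
Let the number $v$ of variables be $\Po(n)$. Given $v$, a family of $j$-clauses of \emph{nominal size} $M$ consists of $\Po(M(v/n)^j)$ random $j$-clauses. The mean number of copies of a given clause then does not depend on $v$.

Let $H_n$ be the cost function of the following independent families. The two \emph{main families} are 2-clauses of nominal size $n$ and 3-clauses of nominal size $\Delta n$. Let $s_1,s_2,\ldots$ enumerate the rationals in $(0,1]$. For each $i\ge1$ there are three further families, each of nominal size $M_i=2^{-i}n^{3/4}$:
\begin{itemize}
\item unit clauses of weight $s_i$;
\item 2-clauses of weight $s_i$;
\item the $i$th \emph{test family}, unit clauses of a weight $\theta_i\in[2^{-i-2},2^{-i-1}]$ chosen below.
\end{itemize}

Uniformly in the weights, $\mathrm{Var}(\min H_n)=O(n)$. To see this, first apply (P4) given $v$. Then apply (P4) to $v$ itself, noting that one more variable changes $\ex[\min H_n\mid v]$ by $O(1+(v/n)^2)$.

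\paragraph{Choice of the test weights.}
Let $\sigma$ be the lexicographically first optimal assignment, and let $K_i$ be the number of clauses of the $i$th test family that it violates. Fix $i$ and write $\min H_n=m(\theta)$ as a function of $\theta=\theta_i$. With $\eta=n^{-1/8}$ we have $m(\theta\pm\eta)\le m(\theta)\pm\eta K_i$, so
\[
\frac{m(\theta+\eta)-m(\theta)}{\eta}\le K_i\le\frac{m(\theta)-m(\theta-\eta)}{\eta}.
\]
Let $\varphi(\theta)\in[0,M_i]$ be the mean of the left side. The mean of the right side is $\varphi(\theta-\eta)$. Both sides have standard deviation $O(n^{5/8})$. Hence
\[
\ex|K_i-\ex K_i|\le2\big(\varphi(\theta-\eta)-\varphi(\theta)\big)+O(n^{5/8}).
\]
The integral of $\varphi(\theta-\eta)-\varphi(\theta)$ over the range of $\theta_i$ is at most $\eta M_i$. So if the $\theta_i$ are chosen independently and uniformly, the average of $\sum_i2^{-i}\,\ex|K_i-\ex K_i|/M_i$ tends to 0, by dominated convergence.

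For each $n$, fix weights for which this sum is at most its average. Since $K_i$ is at most the size of its family, $K_i/M_i$ is bounded in $L^3$ for each fixed $i$. It follows that
\begin{equation}\label{conc1}
\ex K_i^2=(\ex K_i)^2+o(M_i^2).
\end{equation}

\paragraph{The limit.}
Draw independent uniform literals $\ell_1,\ell_2,\ldots$ For $x\in\{0,1\}^m$, let $E_m(x)$ be the minimum of $H_n$ over assignments giving $\ell_1,\ldots,\ell_m$ the values $x$, less $\min H_n$. With probability $1-o(1)$ these literals involve $m$ distinct variables; otherwise set $E_m=0$. The value $E_m(x)$ is at most the number of clauses that meet these variables, so it is tight.

Pass to a subsequence along which $\ex U(F(n;1,\Delta))/n$ tends to its upper limit. Pass to a further subsequence along which $(E_m)_{m\ge0}$ converges in law. The limit is a landscape. Below, $\Pr_n$ denotes probability before the limit.

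\paragraph{Property (L1).}
By (P2), adding a random unit clause or 2-clause of weight $s_i$ changes the law of $H_n$ by $o(1)$ in total variation. This gives (L1) for a single clause of rational weight. Continuity extends it to all weights in $[0,1]$, and induction extends it to all admissible sums.

\paragraph{Property (L2).}
Remove the variable of $\ell_1$ and all clauses that contain it. The law of $v-1$ is within $o(1)$ of that of $v$ in total variation. So what remains is, up to the same error, a copy of $H_n$.

With probability $1-o(1)$, the removed clauses all belong to the main families and contain the removed variable once. Asymptotically, each of $\ell_1$ and $\bar\ell_1$ lies in $\Po(1)$ 2-clauses and $\Po(\lambda)$ 3-clauses, independently. The other literals of these clauses are independent and uniform. In the limit, making $\ell_1$ true thus adds $g_+^1$ to the remaining system, and making it false adds $g_-^1$. The cost of $\ell_1$ is $(X_1-Y_1)_+$, and $h_1$ is this cost truncated at 1.

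\paragraph{Property (L3).}
If $\sigma$ violates a clause $C$ of the $i$th test family, then the literal of $C$ has cost at least $\theta_i$ in $H_n-C$. Conversely, suppose that the literals of two such clauses $C,C'$ both have cost above $2\theta_i$ in $H_n-C-C'$. Then $\sigma$ violates both. By (P3),
\[
\frac{\ex K_i}{M_i}\le\Pr_n[h_1\ge2^{-i-2}]+o(1),\qquad
\frac{\ex K_i^2}{M_i^2}\ge\Pr_n[h_1>2^{-i},\,h_2>2^{-i}]-o(1).
\]
Combining these with~\eqref{conc1} and passing to the limit gives
\[
\Pr[h_1>2^{-i},\,h_2>2^{-i}]\le\Pr[h_1\ge2^{-i-2}]^2\le q^2 .
\]
Letting $i\to\infty$ proves one inequality in (L3). The other holds for any exchangeable sequence.

\paragraph{Property (L4).}
If $\sigma$ violates a clause $C$ of a main family, then every literal of $C$ has cost at least 1 in $H_n-C$. By (P3), the expected number of such clauses is at most $(1+\Delta)\,n\,(\Pr_n[h_1\ge1]+o(1))$. Also $\limsup\Pr_n[h_1\ge1]\le q$. Finally, the main families can be coupled with $F(n;1,\Delta)$ so that they differ in $O(\sqrt n)$ clauses on average. \done

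\section{Proof of Lemma~\ref{pair}}

The function $g_1$ takes only the values 0 and 1. So for $s\in[0,1]$ we have $J(sg_1)=\min(s,u_1)$ and $J(sg_1+g_2)=\min(s+u_2,w)$. Hence
\[
y(s):=J^{sg_1}(g_2)=u_2+\min(s,w-u_2)-\min(s,u_1).
\]
By (L1), $y(s)$ has the law of $u_2$ for every $s$. We claim that, as a consequence,
\begin{equation}\label{flux}
\ex\int_0^1\gamma(s,y(s))\,y'(s)\,ds=0
\end{equation}
for every continuous function $\gamma$ on $[0,1]^2$.

If $\gamma$ is smooth, put $\Gamma(s,y)=\int_0^y\gamma(s,z)\,dz$. The integral in~\eqref{flux} equals
\[
\Gamma(1,y(1))-\Gamma(0,y(0))-\int_0^1\partial_s\Gamma(s,y(s))\,ds .
\]
The expectation of this expression does not change if each $y(s)$ is replaced by $u_2$, and the expression then vanishes. Since $|y'|\le1$, uniform approximation gives~\eqref{flux} for continuous $\gamma$. By truncation and dominated convergence, it also holds for
\[
\gamma(s,y)=\frac1{2\sqrt{\max(s,y)}}\le\frac1{2\sqrt s}.
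\]
Let $I$ be the integral in~\eqref{flux} for this choice, so that $\ex I=0$.

If $w\ge a+b$, then $y'=1$ on $(u_1,w-u_2)$ and $y'=0$ elsewhere. On that interval $\max(s,y)$ increases at unit speed from $b$ to $w-a$.

If $w<a+b$, then $y'=-1$ on $(w-u_2,u_1)$ and $y'=0$ elsewhere. On that interval $y=w-s$. When $w\ge2a$, the quantity $\max(s,y)$ moves at unit speed between the values $b$ and $w-a$. When $w<2a$, it falls from one of $a,b$ to $w/2$ and then rises to the other.

Collecting these cases,
\[
I=\begin{cases}\sqrt{w-a}-\sqrt b&\mbox{if } w\ge2a,\\[2pt] \sqrt{2w}-\sqrt a-\sqrt b&\mbox{if } w\le2a.\end{cases}
\]
For fixed $a$ and $b$, the function $I-\sqrt w$ is continuous and nondecreasing in $w$. Since $w\ge b$, it is at least its value at $w=b$:
\[
I-\sqrt w\ \ge\ \sqrt{b-a}-2\sqrt b+T(a,b).
\]
Taking expectations proves the first assertion.

For the second, (L1) shows that $w-u_1$ has the law of $u_2$, and that $w-u_2$ has the law of $u_1$. Therefore
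\[
\ex\big[\sqrt{w-a}+\sqrt{w-b}\,\big]=\ex\big[\sqrt a+\sqrt b\,\big].
\]
As $\sqrt{w-a}\ge\sqrt{b-a}\ge\sqrt b-\sqrt a$, we get $\ex\sqrt{w-b}\le2\,\ex\sqrt a$. \done

\section{Proof of Lemma~\ref{ties}}

Pairs with $a=0$ contribute to neither side, and we omit them from all expectations. Put $z=\log(b/a)$, so that $\sqrt a=(ab)^{1/4}e^{-z/4}$. For $z<\log2$ we have $T(a,b)=\sqrt a\,\rho(z)$, where
\[
\rho(z)=\sqrt2\,e^{z/2}-1-\sqrt{e^z-1}.
\]
The second derivative of $\sqrt{e^z-1}$ is $e^z(e^z-2)/\big(4(e^z-1)^{3/2}\big)$, so $\rho$ is convex on $[0,\log2]$. At the point where $e^z=1+0.41^2$ we have
\[
z=0.1553\ldots,\qquad \rho=0.1184\ldots,\qquad \rho'=-0.6602\ldots
\]
The tangent there gives $\rho(z)\ge0.22\,(1-3z)$ on $[0,1/3]$. Since $0.22\,e^{-1/12}>0.2$, it follows that
\begin{equation}\label{tri}
\ex T(a,b)\ge0.2\,\ex\big[(ab)^{1/4}(1-3z)_+\big].
\end{equation}

Partition the line into consecutive intervals $I_j$, $j\in\mathbb Z$, of length $1/3$. Let $u$ be one of the two i.i.d.\ variables, and let $m_j=\ex[u^{1/4};\,\log u\in I_j]$. Using $m_im_j\le(m_i^2+m_j^2)/2$,
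\[
\ex\sqrt a\le\sum_{i,j}m_im_j\,e^{-(|i-j|-1)_+/12}\le\Big(1+\frac2{1-e^{-1/12}}\Big)\sum_jm_j^2\le26.1\sum_jm_j^2 .
\]
Now shift the partition uniformly at random. Two points at distance $z$ share an interval with probability $(1-3z)_+$. So the average of $\sum_jm_j^2$ is the expectation on the right of~\eqref{tri}. The lemma follows, since $0.2/26.1>0.0075$. \done

\section{Proof of Lemma~\ref{back}}\label{s:back}

Fix $t$. Write $g_\pm=g_\pm^t$, $D=X_t-Y_t$ and $f(x)=\sqrt{|x|}$. For fresh clauses $g_1,g_2,\ldots$ let
\[
u_i^\pm=J^{g_\pm}(g_i),\qquad w^+=J^{g_+}(g_1+g_2).
\]
By (P1) and the symmetry between the two sides, $G''(t)=2\mu^2\,\ex[S_t+R_t]$, where
\begin{eqnarray*}
S_t&=&f(D+w^+)-f(D+u_1^+)-f(D+u_2^+)+f(D),\\
R_t&=&f(D+u_1^+-u_2^-)-f(D+u_1^+)-f(D-u_2^-)+f(D).
\end{eqnarray*}
We define $S_0$ and $R_0$ using the same $g_1,g_2$, with $g_\pm$ replaced by 0. Let $\mathcal G$ be generated by the types of $g_1,g_2$ and the landscape on their coordinates. Throughout we use $|f(x)-f(y)|\le\sqrt{|x-y|}$.

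\paragraph{Two clauses on the same side.}
Let $a^+\le b^+$ be the ordered values of $u_1^+,u_2^+$. Then
\[
|S_t|\le Z_t:=\sqrt{w^+-b^+}+\sqrt{a^+}.
\]
By (L1) and Lemma~\ref{pair}, $\ex Z_t=\ex Z_0\le3\Theta$.

Let $A$ be the event that $J(g_-)=0$ and that $J^g(g_+)=0$ for each $g\in\{0,g_1,g_2,g_1+g_2\}$. On $A$ we have $D=0$, $u_1^+=u_1$, $u_2^+=u_2$ and $w^+=w$. So $S_t=S_0$ and $Z_t=Z_0$ on $A$. By~\eqref{free}, $\Pr[A^c\mid\mathcal G]\le5t\alpha$. Since $Z_0$ is $\mathcal G$-measurable,
\[
\ex[Z_t;A^c]=\ex Z_t-\ex[Z_0;A]=\ex[Z_0;A^c]\le15\,t\alpha\Theta .
\]
Therefore $\ex[S_t-S_0]\le\ex[Z_t+Z_0;A^c]\le30\,t\alpha\Theta$.

\paragraph{Two clauses on opposite sides.}
Here
\[
|R_t|\le Z'_t:=2\sqrt{\min(u_1^+,u_2^-)}.
\]
The pairs $(u_i^+,u_i^-)$, $i\ge1$, are exchangeable. Let $\beta^\pm(s)$ be the limiting frequency of the events $u_i^\pm>s$. By Cauchy--Schwarz and (L1),
\[
\Pr[u_1^+>s,\,u_2^->s]=\ex[\beta^+(s)\beta^-(s)]\le\sqrt{\ex[\beta^+(s)^2]\;\ex[\beta^-(s)^2]}=\Pr[a>s].
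\]
Hence $\ex Z'_t\le\ex Z'_0=2\Theta$.

Let $A'$ be the event that $J(g_+)$, $J^{g_1}(g_+)$, $J(g_-)$ and $J^{g_2}(g_-)$ all vanish. On $A'$ we have $R_t=R_0$ and $Z'_t=Z'_0$, and by~\eqref{free} its complement has conditional probability at most $4t\alpha$. As before,
\[
\ex[Z'_t;(A')^c]\le\ex[Z'_0;(A')^c]\le8\,t\alpha\Theta .
\]
Therefore $\ex[R_t-R_0]\le16\,t\alpha\Theta$. Adding the two estimates and multiplying by $2\mu^2$ proves the lemma. \done

\section{The upper bound}\label{s:upper}

It remains to prove that $\Delta_c\le31/45$.

\begin{lemma}\label{interp}
Let $\eta,\eta'$ be i.i.d.\ in $[0,1]$, with tail $f(s)=\Pr[\eta>s]$. Let $X$ and $Y$ be independent, each the sum of $\Po(c)$ independent copies of $\eta$ and $\Po(3\Delta/2)$ independent copies of $\min(\eta,\eta')$. Then
\[
\frac1n\,\ex U(F(n;c,\Delta))\ \ge\ \mathcal B(c,\Delta):=\ex\min(X,Y)-\int_0^1\big(cf^2+2\Delta f^3\big)\,ds .
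\]
\end{lemma}

\noindent{\bf Proof.} For $t\in[0,1]$, let $H_t$ be the cost function of $F(n;tc,t\Delta)$ together with two families of random unit clauses. The first has $\Po(2c(1-t)n)$ members, with independent weights distributed as $\eta$. The second has $\Po(3\Delta(1-t)n)$ members, with independent weights distributed as $\min(\eta,\eta')$. Let $\beta(s)$ be the fraction of literals whose cost in $H_t$ exceeds $s$. By (P1),
\[
\frac1n\frac d{dt}\,\ex\min H_t=\ex\int_0^1\big[c(\beta^2-2\beta f)+\Delta(\beta^3-3\beta f^2)\big]\,ds\ \ge\ -\int_0^1\big(cf^2+2\Delta f^3\big)\,ds .
\]
At $t=0$ the variables decouple, and $\ex\min H_0=n\,\ex\min(X,Y)$. \done

\medskip
The function $\mathcal B$ is continuous in $c$, and $U$ has variance $O(n)$ by (P4). So if $\mathcal B(1,\Delta)>0$ for some choice of $\eta$, then for some $c<1$ the formula $F(n;c,\Delta)$ is \whp\ unsatisfiable.

Let $V_1,V_2,V_3$ be i.i.d.\ in $(0,1]$, with tail $\phi$ and order statistics $a\le b\le d$. Let $\eta$ equal $V_1$ with probability $\varepsilon$, and 0 otherwise. For $c=1$, uniformly in $s\ge0$,
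\[
\Pr[X>s]=\varepsilon\phi(s)+\varepsilon^2\Big(\tfrac32\Delta\,\phi(s)^2+\tfrac12\Pr[V_1+V_2>s]-\phi(s)\Big)+O(\varepsilon^3).
\]
We have $\ex\min(X,Y)=\int_0^\infty\Pr[X>s]^2\,ds$. The range $s>2$ contributes at most $\Pr[X>2]\,\ex X=O(\varepsilon^4)$. The terms of order $\varepsilon^2$ in $\mathcal B$ cancel, leaving
\[
\mathcal B(1,\Delta)=\varepsilon^3\big(\Delta\,\ex a+\ex\min(V_1+V_2,V_3)-2\,\ex\min(V_1,V_2)\big)+O(\varepsilon^4).
\]
By symmetry, $\ex\min(V_1,V_2)=\frac13\ex[2a+b]$ and $\ex\min(V_1+V_2,V_3)=\frac13\ex[a+b+\min(a+b,d)]$. Hence $\mathcal B(1,\Delta)>0$ for small $\varepsilon$ whenever
\begin{equation}\label{ratio}
\Delta>\frac23+\frac13\cdot\frac{\ex(a+b-d)_+}{\ex a}.
\end{equation}

The ratio in~\eqref{ratio} is invariant under scaling, so any bounded positive $V_i$ may be used. Take $V_i=\min(W_i,K)$, where $\Pr[W_i>y]=y^{-1/3}$ for $y\ge1$. Then $\ex a=1+\log K$. Let $a'\le b'\le d'$ be the order statistics of the $W_i$.

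On the event $b'\ge K/2$ we use $(a+b-d)_+\le a$. This event contributes at most $3\,(2/K)^{2/3}\,\ex V_1=O(1)$ to the numerator.

On the event $b'<K/2$ we have $(a+b-d)_+=(a'+b'-d')_+$. The minimum $a'$ has density $x^{-2}$ on $[1,\infty)$. Given $a'$, the other two values are distributed as $a'W_1$ and $a'W_2$. So this event contributes at most
\[
\ex[a';\,a'<K]\;\ex\big(1-|W_1-W_2|\big)_+=\log K\cdot\ex\big(1-|W_1-W_2|\big)_+ .
\]
By Cauchy--Schwarz, the density of $W_1-W_2$ is at most $\int_1^\infty\frac19y^{-8/3}\,dy=\frac1{15}$. Hence the last expectation is at most $1/15$.

Letting $K\to\infty$, we see that~\eqref{ratio} can be satisfied whenever $\Delta>2/3+1/45=31/45$. This completes the proof of Theorem~\ref{bounds}. \done

\section{Conclusions}\label{conc}

We have shown that the tricritical point of $(2+p)$-SAT lies strictly above $2/5$, the value reached by {\sc Unit Clause}. Our two bounds on $\Delta_c$ both exceed $2/3$ for the same reason: the costs of two random literals are nearly tied with a probability that cannot be made negligible. For the lower bound, Lemma~\ref{ties} turns this into a gain. For the upper bound, the excess over $2/3$ in~\eqref{ratio} comes from triples whose two largest costs differ by less than the smallest. We have optimized neither estimate.

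Theorem~\ref{three} uses only one of the many identities that costs must satisfy, and $32/9$ is still far from $4.267$. Further identities are available by separating variables according to their degrees, or by using nonlinear test functions as in Section~\ref{ground}.

We end with three questions.
\begin{enumerate}
\item What is the exact value of $\Delta_c$?
\item Is there a $\Delta>2/3$ such that, for every $c<1$, a polynomial-time algorithm satisfies $F(n;c,\Delta)$ \whp?
\item Can inequalities of this kind prove that $r_3>4$?
\end{enumerate}

\end{document}
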